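\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Nodal domain growth for polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Polygonal billiards, nodal domains, boundary values of eigenfunctions, flat strips}
\subjclass[2020]{35P20, 35B05, 37C83}

\begin{document}

\begin{abstract}
We show that almost every Dirichlet eigenfunction of an arbitrary plane polygon, with eigenvalue $\lambda^2$, has at least
$$\lambda^{\frac12+\frac1{1000}}$$
nodal domains. For an arbitrary bounded Lipschitz plane domain, with Dirichlet or Neumann conditions, we obtain the lower bound $\lambda^{1/2}(\log\lambda)^{-3}$. This answers, for such domains, Hoffmann-Ostenhof's question of whether the nodal count must be unbounded. The gain for polygons comes from following eigenfunctions along the flat strips of orbits that avoid the vertices, an idea taken from Hassell--Hillairet--Marzuola \cite{HHM}.
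\end{abstract}

\maketitle

\section{Introduction}\label{one}

Let $B$ be a plane polygon, by which we mean a bounded connected Lipschitz domain whose boundary consists of finitely many segments. Its angles are arbitrary, and it may be non-convex or have holes. Let $(u_j)$ be any real orthonormal basis of eigenfunctions of $\Delta=-\partial_x^2-\partial_y^2$, with $\Delta u_j=\lambda_j^2u_j$ and $\lambda_j\ge0$ nondecreasing. We write $N(u_j)$ for the number of nodal domains of $u_j$, and we say that a property holds for \emph{almost all} $j$ if it fails only on a set of natural density zero. We will prove the following.

\begin{thm}\label{ThmPoly}
For every polygon $B$ and every real orthonormal basis of Dirichlet eigenfunctions,
$$N(u_j)\ge\lambda_j^{\frac12+\frac1{1000}}\qquad\text{for almost all }j.$$
\end{thm}

A slightly weaker bound holds whatever the shape of the domain.

\begin{thm}\label{ThmLip}
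Let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain. For every real orthonormal basis of Dirichlet (or Neumann) eigenfunctions and all $\lambda\ge2$,
$$\sum_{\lambda_j\le\lambda}\frac1{N(u_j)}\le C(\Omega)\,\lambda^{3/2}(\log\lambda)^2 .$$
Moreover $N(u_j)\ge\lambda_j^{1/2}(\log\lambda_j)^{-3}$ for almost all $j$.
\end{thm}

Courant's theorem gives $N(u_j)\le j$. On the other hand, Stern's examples on the square have two nodal domains at arbitrarily high energy \cite{CH}, so an exceptional set of $j$ cannot be avoided. Hoffmann-Ostenhof \cite{HO} asked whether $N(u_j)$ must even be unbounded.

Apart from separable examples, the earlier answers known to us rely on arithmetic or on ergodicity. For Hecke--Maass forms, Ghosh, Reznikov and Sarnak \cite{GRS} proved a power lower bound under the Lindel\"of hypothesis; see \cite{J,JJ} for unconditional results. Jung and Zelditch \cite{JZ1,JZ2} proved that $N(u_j)\to\infty$ along a sequence of density one on negatively curved surfaces with a reflection symmetry, and on nonpositively curved surfaces with concave boundary. Zelditch \cite{Z} obtained a logarithmic rate in negative curvature. Hezari \cite{He} proved divergence along a sequence of density one, without a rate, for ergodic billiards with piecewise smooth boundary. To our knowledge, unboundedness was open for general polygons and for general smooth domains, and no power rate was known for any ergodic plane billiard.

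As in \cite{GRS,JZ2}, we produce nodal domains from sign changes on the boundary. What is needed for this is a lower bound on the boundary values in $L^1$, so we introduce the following condition.

\begin{defn}
The \emph{boundary value} of $u_j$ is $\psi_j=\lambda_j^{-1}\partial_\nu u_j$ in the Dirichlet case and $\psi_j=u_j|_{\partial\Omega}$ in the Neumann case. For $0<a<1$, the basis satisfies condition $(L_a)$ if there is $c>0$ such that
$$\|\psi_j\|_{L^1(\partial\Omega)}^2\ge c\,\lambda_j^{a-1}\qquad\text{for almost all }j.$$
\end{defn}

Both results above are deduced from the following main theorem.

\begin{thm}\label{ThmMain}
Let $\Omega$ and $(u_j)$ be as in Theorem~\ref{ThmLip}. Then, for $\lambda\ge2$,
\begin{equation}\label{est}
\sum_{\lambda_j\le\lambda}\frac{\|\psi_j\|^2_{L^1(\partial\Omega)}}{N(u_j)}\le C(\Omega)\,\lambda(\log\lambda)^2 .
\end{equation}
If $(L_a)$ holds, then $N(u_j)\ge\lambda_j^a(\log\lambda_j)^{-3}$ for almost all $j$.
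\end{thm}

We will show that $(L_{1/2})$ always holds (Proposition~\ref{half}), and that the Dirichlet eigenfunctions of a polygon satisfy $(L_a)$ with $a=\frac12+\frac1{900}$ (Proposition~\ref{beyond}). Theorem~\ref{ThmPoly} follows at once from the latter and Theorem~\ref{ThmMain}.

\begin{rem}
The value $a=\frac12$ is that of a Gaussian beam, whose boundary value has height $\lambda^{1/4}$ on an arc of length $\lambda^{-1/2}$. To pass it we use the scheme by which Hassell, Hillairet and Marzuola \cite{HHM} proved that eigenfunctions of a polygon have mass near the vertices. On the double of the polygon, the orbits that avoid a neighbourhood of the conical points fill flat strips. The number of strips is limited by a packing argument (see also \cite{GKT,DG}), and an eigenfunction pulled back to a strip can be studied by Euclidean methods. In \cite{HHM} the neighbourhood is fixed and the orbits are infinite. Here the orbits have length about $T=\lambda^{1/100}$, and the neighbourhood has radius about $1/T$.
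\end{rem}

\begin{rem}
We have not optimized the number $\frac1{1000}$. Our bounds remain far from the order $\lambda_j^2$ expected for typical eigenfunctions, and we say nothing about closed surfaces.
\end{rem}

Section~\ref{two} collects the facts that we need about boundary values and about strips on the double of a polygon. In Section~\ref{three} we prove Theorem~\ref{ThmMain} and verify $(L_{1/2})$, which gives Theorem~\ref{ThmLip}; strips play no role there. In Section~\ref{four} we treat polygons. Transport along strips shows that most $\psi_j$ are reproduced by an explicit kernel, which is an average over many reflections. We prove that this kernel is seldom large, and deduce that few of the $\psi_j$ can be small in $L^1$.

\section{Boundary values, polygons and strips}\label{two}

We use the following standard facts about a bounded Lipschitz domain $\Omega\subset\R^2$. Its boundary is a finite union of disjoint rectifiable Jordan curves. Eigenfunctions are continuous on $\overline\Omega$, and Weyl's law gives $\lambda_j^2\sim4\pi j/|\Omega|$. If $v\in H^1_0(\Omega)$ is real and $\Delta v\in L^2$, then $\partial_\nu v\in L^2(\partial\Omega)$, Green's formula holds, and so does Rellich's identity
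\begin{equation}\label{rellich}
\int_{\partial\Omega}(Z\cdot\nu)|\partial_\nu v|^2=\int_\Omega\Big(-2\Delta v\;Z\cdot\nabla v+2\,DZ(\nabla v,\nabla v)-(\operatorname{div}Z)|\nabla v|^2\Big)
\end{equation}
for every smooth vector field $Z$. If moreover $\Delta v$ is bounded, then $\nabla v$ has nontangential limit $(\partial_\nu v)\nu$ at almost every boundary point. For these statements about $v$, see \cite{JK,V}.

For a polygon $B$, we let $V$ be the set of vertices and put $\Gamma_\eta=\{x\in\partial B:\dist(x,V)>\eta\}$. Norms of functions on the boundary are written $\|\cdot\|_p$. The next lemma is of a well-known type; compare \cite{HT,BH}.

\begin{lem}\label{trace}
Let $f\in L^2(\partial\Omega)$ and $\lambda\ge1$. The constants below depend only on the domain.

(i) For either boundary condition, $\sum_{\lambda_j\le\lambda}|\langle\psi_j,f\rangle|^2\le C\lambda\|f\|_2^2$.

(ii) For the Dirichlet condition, $c\le\|\psi_j\|_2\le C$, and for every $\mu\geq 0$ we have $\sum_{|\lambda_j-\mu|\le1}|\langle\psi_j,f\rangle|^2\le C\|f\|_2^2$.

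(iii) For the Dirichlet condition on a polygon, and $\lambda^{-1}\le\eta\le1$,
$$\sum_{\lambda_j\le2\lambda}\|\psi_j\|^2_{L^2(\partial B\setminus\Gamma_\eta)}\le C\eta\lambda^2$$
when the sum is restricted to $\lambda_j\ge\lambda$.
\end{lem}

\begin{proof}
Choose $Z$ with $Z\cdot\nu\ge c>0$ almost everywhere. Writing $\Delta v=(\Delta-\mu^2)v+\mu^2v$ in \eqref{rellich} and integrating the second term by parts gives
\begin{equation}\label{upper}
\|\partial_\nu v\|_2^2\le C\big(\|(\Delta-\mu^2)v\|\,\|\nabla v\|+\|\nabla v\|^2+\mu^2\|v\|^2\big),
\end{equation}
with norms in $L^2(\Omega)$ on the right. For $v=\sum_{|\lambda_j-\mu|\le1}c_j\lambda_j^{-1}u_j$ this yields $\|\sum c_j\psi_j\|_2^2\le C\sum|c_j|^2$, and the upper bounds in (ii) follow by duality. Taking $Z(z)=z$ and $v=u_j$ in \eqref{rellich} gives $\int(z\cdot\nu)\psi_j^2=2$, hence the lower bound.

The Dirichlet case of (i) follows by summing (ii) over windows. The Neumann case follows by duality from the trace inequality $\|v|_{\partial\Omega}\|_2^2\le C\|v\|\,\|v\|_{H^1}$, applied to $v=\sum_{\lambda_j\le\lambda}c_ju_j$.

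For (iii), let $U_r$ be the $r$-neighbourhood of $V$ in $B$ and put $m_j=\|u_j\|_{L^2(U_{3\eta})}$. Caccioppoli's inequality gives $\|\nabla u_j\|_{L^2(U_{2\eta})}\le C\lambda m_j$. Apply \eqref{upper} with $\mu=\lambda_j$ and $v=\zeta u_j$, where $\zeta$ is a standard cutoff equal to $1$ on $U_\eta$ and supported in $U_{2\eta}$. We get $\|\psi_j\|^2_{L^2(\partial B\setminus\Gamma_\eta)}\le Cm_j^2/\eta$. The Dirichlet heat kernel is dominated by the free one, so $\sum_{\lambda_j\le2\lambda}u_j(z)^2\le C\lambda^2$ for all $z$. Hence $\sum m_j^2\le C\eta^2\lambda^2$.
\end{proof}

Let $X$ be the double of the polygon $B$. It is a flat surface with a finite set $P$ of conical points corresponding to $V$, and we regard $\partial B$ as a subset of $X$. A Dirichlet eigenfunction of $B$ extends by odd reflection to a smooth solution of the same equation on $X\setminus P$.

For $x\in\partial B\setminus V$ we use the first copy of $B$ to identify the tangent plane of $X$ at $x$ with $\R^2$, placing the origin at $x$. Let $E_x$ denote the exponential map in these coordinates. We say that $p\in\R^2$ is \emph{$s$-clear from $x$} if $E_x$ is defined on the segment $[x,p]$ and maps it to a geodesic staying at distance greater than $s$ from $P$.

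\begin{lem}\label{strip}
There is $c_0>0$ such that the following hold for all small $s$.

(i) If $p$ is $s$-clear from $x$, then $E_x$ is a local isometry from the $s$-neighbourhood of $[x,p]$ into $X\setminus P$. Every point within $s/2$ of $[x,p]$ is $s/2$-clear from $x$.

(ii) Let $x,x'$ lie on the same side, with $|x-x'|\le c_0s$. Let $p$ and $p'$ be $s$-clear from $x$ and $x'$ respectively, and suppose that $E_x(p)=E_{x'}(p')$. Then either $p=p'$ or $|p-p'|>c_0s$.
\end{lem}

\begin{proof}
(i) At each point of the geodesic, the exponential map is a local isometry on the disc of radius $s$. These maps glue to a local isometry defined on the $s$-neighbourhood of $[x,p]$. This neighbourhood is convex and contains $x$, so the glued map is $E_x$. The last assertion follows by convexity.

(ii) Suppose that $|p-p'|\le c_0s$, with $c_0<1$. Then $[x',p']$ lies in the strip given by (i), and $E_{x'}=E_x$ along it. So $[p,p']$ is mapped to a geodesic loop of length at most $c_0s$, based at distance greater than $s$ from $P$. As $X$ is compact with finitely many conical points, such a loop is trivial if $c_0$ is small enough.
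\end{proof}

Finally we recall some facts about the billiard in $B$. Its phase space $M$ consists of the pairs $(x,\theta)$ with $x\in\partial B\setminus V$ and $\theta\in(0,\pi)$ the angle with the side. The billiard map preserves $dm=\sin\theta\,dx\,d\theta$. We write $(x_n,\theta_n)$ for the $n$-th iterate of $(x,\theta)$, and $\ell_n$ for the length of the first $n$ chords.

The measure $m$ is the usual measure on oriented lines, and a line contains a bounded number of chords. Together with invariance, this gives
\begin{equation}\label{crofton}
m\{\text{one of the first $n$ chords comes within $s$ of $V$}\}\le Cns .
\end{equation}
An orbit in a wedge has a bounded number of reflections, so
\begin{equation}\label{length}
cn-C\le\ell_n\le Cn .
\end{equation}
Note also that, for small $s$, a point of $\Gamma_s$ is at distance at least $cs$ from all the other sides.

\section{Proof of the main theorem}\label{three}

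We begin with the topological step, which is a variant of the arguments in \cite{GRS,JZ2}. Let $\Gamma$ be one of the curves of $\partial\Omega$, parametrized by arclength on $[0,L)$.

\begin{lem}\label{signs}
The interval $[0,L)$ can be divided into at most $2N(u_j)-1$ intervals, on each of which either $\psi_j\ge0$ almost everywhere or $\psi_j\le0$ almost everywhere.
\end{lem}

\begin{proof}
Call $t$ regular if $\psi_j(t)\neq0$ and $\Gamma(t)$ is the endpoint of an open segment in $\Omega$ on which $u_j$ has the sign of $-\psi_j(t)$ (Dirichlet case) or of $\psi_j(t)$ (Neumann case). Almost every $t$ with $\psi_j(t)\ne0$ is regular. This follows from the nontangential convergence of $\nabla u_j$ in the first case, and from continuity in the second. For regular $t$, let $D(t)$ be the nodal domain containing such a segment.

Let $t_1<\dots<t_n$ be regular points at which the signs of $\psi_j$ alternate, and consider the word $D(t_1)\cdots D(t_n)$. Adjacent letters are different. There is no subsequence $D,D',D,D'$ with $D\ne D'$. Indeed, this would give two disjoint arcs on the same side of the Jordan curve $\Gamma$, with interlaced endpoints on $\Gamma$.

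A word on $N$ letters with these two properties has length at most $2N-1$. This is proved by induction. If the first letter does not recur, delete it. Otherwise the letters between its first two occurrences never appear later, and we apply the induction hypothesis to that block and to the part of the word following it. Thus $n\le2N(u_j)-1$.

For regular $t$, let $n(t)$ be the greatest length of an alternating sequence ending at $t$. This function is nondecreasing, and it increases strictly between points of opposite sign. Its level sets determine the required intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
It is enough to prove \eqref{est} for each curve $\Gamma$. If $I$ runs over the intervals of Lemma~\ref{signs}, then
$$\|\psi_j\|^2_{L^1(\Gamma)}=\Big(\sum_I\Big|\int_I\psi_j\Big|\Big)^2\le2N(u_j)\sum_I\Big|\int_I\psi_j\Big|^2 .$$
These intervals depend on $j$, and we remove this dependence by the dyadic device of Rademacher and Menshov. Let $\mathcal D_k$ be the partition of $[0,L)$ into $2^k$ equal intervals, and choose $K$ with $\lambda^2\le2^K<2\lambda^2$. Each $I$ is a disjoint union of at most two members of each $\mathcal D_k$, $0\le k\le K$, and at most two intervals of length at most $2^{-K}L$. Since the intervals $I$ are disjoint, the Cauchy--Schwarz inequality gives
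$$\sum_I\Big|\int_I\psi_j\Big|^2\le(2K+4)\Big(\sum_{k=0}^K\sum_{J\in\mathcal D_k}\Big|\int_J\psi_j\Big|^2+2^{-K}L\|\psi_j\|_2^2\Big).$$
Now sum over $\lambda_j\le\lambda$. By Lemma~\ref{trace}(i) with $f=\mathbf 1_J$, each value of $k$ contributes at most $C\lambda L$ to the bracket. The same lemma gives $\|\psi_j\|_2^2\le C\lambda$, and there are $O(\lambda^2)$ indices, so the last term contributes $O(\lambda)$. This proves \eqref{est}.

Suppose that $\lambda/2\le\lambda_j\le\lambda$, that $j$ satisfies the inequality in $(L_a)$, and that $N(u_j)<\lambda_j^a(\log\lambda_j)^{-3}$. Then $j$ contributes at least $c\lambda^{-1}(\log\lambda)^3$ to \eqref{est}. There are therefore $O(\lambda^2/\log\lambda)$ such $j$, and the second assertion follows from Weyl's law.
\end{proof}

Theorem~\ref{ThmLip} is now an immediate consequence of the next proposition, which has no exceptional set. It is a boundary counterpart of the bound $\|u\|_{L^1}\ge c\lambda^{-1/4}$ of Sogge and Zelditch \cite{SZ} on closed surfaces. The idea of expressing the norm of an eigenfunction through the energy derivative of the free Green function is familiar from boundary integral methods.

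\begin{prop}\label{half}
For either boundary condition, and all $j$ with $\lambda_j\ge1$, we have $\|\psi_j\|_1^2\ge c(\Omega)\lambda_j^{-1/2}$.
\end{prop}

\begin{proof}
Drop the index $j$. Let $U$ be the extension of $u$ by zero to $\R^2$, and put $g=(\Delta-\lambda^2)U$. By Green's formula, $\langle g,\varphi\rangle=\int_{\partial\Omega}(\varphi\,\partial_\nu u-u\,\partial_\nu\varphi)$ for smooth $\varphi$. Hence, for either boundary condition,
\begin{equation}\label{gbound}
|\langle g,\varphi\rangle|\le\|\psi\|_1\sup_{\partial\Omega}\big(\lambda|\varphi|+|\nabla\varphi|\big).
\end{equation}

The function $\frac i4H_0^{(1)}(k|z|)$ is a fundamental solution of $\Delta-k^2$. Differentiating in $k^2$ at $k=1$, we see that
$$G(z)=-\tfrac i8|z|H_1^{(1)}(|z|)\qquad\text{satisfies}\qquad(\Delta-1)^2G=\delta_0 .$$
Let $\rho\ge0$ be a smooth radial function of integral $1$ supported in $|z|\le r$, where $r$ will be fixed below. By the asymptotics of Hankel functions, $G*\rho$ and its derivatives of order at most two are $O((1+|z|)^{1/2})$. Put
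$$G_\lambda(z)=\lambda^{-2}(G*\rho)(\lambda z),\qquad\rho_\lambda(z)=\lambda^2\rho(\lambda z),$$
so that $(\Delta-\lambda^2)^2G_\lambda=\rho_\lambda$. Using \eqref{gbound} in both variables, we obtain
$$|\langle U,\rho_\lambda*U\rangle|=|\langle g,G_\lambda*g\rangle|\le C_r\lambda^{1/2}\|\psi\|_1^2 .$$

It remains to bound the left side from below. The function $u|u|$ has norm $O(\lambda)$ in $W^{1,1}(\Omega)$. By the trace theorem, $U|U|$ has total variation $O(\lambda)$ on $\R^2$. Since $(s-t)^2\le2\big|s|s|-t|t|\big|$ for real $s,t$, we get $\|U(\cdot+h)-U\|_{L^2}^2\le C\lambda|h|$. Therefore
$$\langle U,\rho_\lambda*U\rangle=1-\frac12\int\rho_\lambda(h)\,\|U(\cdot+h)-U\|_{L^2}^2\,dh\ge1-Cr .$$
This is at least $\frac12$ if $r$ is small enough in terms of $\Omega$.
\end{proof}

\section{Condition $(L_a)$ for polygons}\label{four}

In this section $B$ is a polygon and the boundary condition is Dirichlet. Our aim is the following proposition.

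\begin{prop}\label{beyond}
Every real orthonormal basis of Dirichlet eigenfunctions of $B$ satisfies $(L_a)$ with $a=\frac12+\frac1{900}$.
\end{prop}

We first fix some notation. Let $\eta>0$ be small and fixed, let $\lambda$ be large in terms of $B$ and $\eta$, and put
$$T=\lfloor\lambda^{1/100}\rfloor,\qquad T_0=\lfloor T^{1/4}\rfloor,\qquad w=\eta/T .$$
The constants $C_B,c_B$ depend only on $B$ and may change from line to line. The constants implicit in $\lesssim$, $\gtrsim$ and $O(\cdot)$ may also depend on $\eta$.

An integer $n\in(T,2T]$ is \emph{admissible} for $(x,\theta)\in M$ if
$$\sin\theta_n>\eta\qquad\text{and}\qquad|x_{n+k}-x_n|>w\quad\text{for }1\le k\le T_0 .$$
Let $\mathcal G$ be the set of $(x,\theta)\in M$ such that
\begin{enumerate}
\item $x\in\Gamma_\eta$ and $\sin\theta>\eta$;
\item the first $3T$ chords stay at distance greater than $w$ from $V$;
\item at least $T/2$ integers are admissible.
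\end{enumerate}
The set $\mathcal G$ is open, and it contains most of the phase space.

\begin{lem}\label{good}
We have $m(M\setminus\mathcal G)\le C_B\eta$.
\end{lem}

\begin{proof}
Conditions (1) and (2) fail on a set of measure at most $C_B\eta$, by \eqref{crofton}. Let $Q$ be the set of $(x,\theta)$ such that $|x_k-x|\le w$ for some $1\le k\le T_0$. We claim that $m(Q)\lesssim T^{-1/12}$. Given this, invariance of $m$ shows that each $n$ is inadmissible on a set of measure at most $C_B\eta$, and Markov's inequality takes care of (3).

To prove the claim, put $s=T^{-1/3}$. By \eqref{crofton} we may discard the orbits whose first $T_0$ chords come within $s$ of $V$, since they have measure $O(T^{-1/12})$. Let $(x,\theta)\in Q$ be one of the others, with $|x_k-x|\le w$. As $w$ is much smaller than $s$, the points $x_k$ and $x$ lie on the same side, and $\ell_k\gtrsim s$.

Let $z$ be the point of the plane at distance $\ell_k$ from $x$ in the direction $\theta$, so that $E_x(z)=x_k$. By Lemma~\ref{strip}(i) there is a point $p$ with $|p-z|\le w$ which is $s/2$-clear from $x$ and satisfies
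$$E_x(p)=x,\qquad s\lesssim|p-x|\lesssim T_0 .$$
For fixed $x$, the points $p$ with these properties are $c_0s/2$-separated, by Lemma~\ref{strip}(ii). Each of them accounts for a set of $\theta$ of measure $O(w/|p-x|)$. The sum of these quantities is $O(wT_0s^{-2})=O(T^{-1/12})$, which proves the claim.
\end{proof}

We now construct the kernel. Cover $\R$ by open intervals $I_q$ of length $c_B\eta^2T^{-2}$, each point lying in at most two of them. Take a partition of unity $\phi_q\in C_c^\infty(I_q)$ with $0\le\phi_q\le1$ and $|\phi_q''|\lesssim T^4$.

Fix $x\in\Gamma_\eta$, and let $(r,\theta)$ be polar coordinates centred at $x$, with $\theta$ measured from the side. Call $q$ \emph{good} if $(x,\theta^*)\in\mathcal G$ for some $\theta^*\in I_q$. There are $O(T^2)$ good $q$. As $\mathcal G$ is open, we may take for $\theta^*$ the first such rational number in a fixed enumeration, and then everything below is measurable in $x$. Let $\mathcal A_q$ be the set of admissible integers for $(x,\theta^*)$.

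For $n\in\mathcal A_q$, let $z_n$ be the point with polar coordinates $(\ell_n,\theta^*)$. It is $w$-clear from $x$, and $E_x(z_n)=x_n$. There is a line through $z_n$ which $E_x$ maps, near $z_n$, into the side containing $x_n$. Let $\Sigma_{q,n}$ be its intersection with the sector $\{\theta\in I_q\}$. We have $\sin\theta_n>\eta$ and $\ell_n\le C_BT$. So, if the constant in the length of $I_q$ is small enough, $\Sigma_{q,n}$ is a segment lying within $w/2$ of $z_n$. It is mapped isometrically by $E_x$ onto a segment of $\partial B$ lying within $w/2$ of $x_n$. For fixed $q$ the segments $\Sigma_{q,n}$ are disjoint, since the preimage of $\partial B$ is locally a single line.

Let $D_{q,n}$ be the triangle with apex $x$ and base $\Sigma_{q,n}$. All its points are $w/2$-clear from $x$. Extend $u_j$ to $X$ by odd reflection. Then $u_j\circ E_x$ vanishes on $\Sigma_{q,n}$, and its outward normal derivative there is $\epsilon_{q,n}\lambda_j\psi_j\circ E_x$, for a sign $\epsilon_{q,n}$ independent of $j$. For a point $p$ with polar coordinates $(r,\theta)$, and for $y\in\partial B$, we define
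\begin{align*}
a(x,p)&=\frac i2\,r^{-1/2}\sin\theta\sum_{q\text{ good}}\frac{\phi_q(\theta)}{|\mathcal A_q|}\sum_{n\in\mathcal A_q}\epsilon_{q,n}\mathbf 1_{\Sigma_{q,n}}(p),\\
K_\mu(x,y)&=\sum_{p:\;E_x(p)=y}a(x,p)\,e^{i\mu|x-p|}.
\end{align*}
We put $K_\mu(x,y)=0$ for $x\notin\Gamma_\eta$, and we use the same letter for the integral operator on $\partial B$ with this kernel.

By \eqref{length} and the definition of $\mathcal G$, wherever $a(x,p)\ne0$ we have
\begin{equation}\label{amp}
|a(x,p)|\lesssim T^{-3/2},\qquad r\lesssim T,\qquad r\sin\theta\gtrsim T .
\end{equation}
We also need two bounds on $S(x,y)=\sum_{E_x(p)=y}|a(x,p)|^2$, namely
\begin{equation}\label{S}
S(x,y)\lesssim T^{-1/4},\qquad\int_{\partial B}S(x,y)\,dy\lesssim T^{-1}.
\end{equation}
To see these, note that $S(x,y)$ is at most $O(T^{-3})$ times the number of pairs $(q,n)$ with $y\in E_x(\Sigma_{q,n})$. If $n<n'$ both occur with the same $q$, then $|x_n-x_{n'}|\le w$, so that $n'-n>T_0$ by admissibility. The number of pairs is therefore $O(T^3/T_0)$, which gives the first bound. The second holds because there are $O(T^3)$ segments in all, each of length at most $w$.

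Proposition~\ref{beyond} will follow from two properties of this kernel. The first is that it reproduces most of the boundary values.

\begin{lem}\label{reproduce}
All but $C_B\eta\lambda^2$ of the indices $j$ with $\lambda\le\lambda_j\le2\lambda$ satisfy
\begin{equation}\label{rep}
|\langle K_{\lambda_j}\psi_j,\psi_j\rangle|\ge c_B\lambda^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Choose $r_0=c_B\eta$ so that, for every $x\in\Gamma_\eta$, the half-disc $\{0<r<2r_0,\ 0<\theta<\pi\}$ lies in $B$ and has its diameter in a side. Let $\chi(r)$ be smooth, equal to $0$ for $r\le r_0$ and to $1$ for $r\ge2r_0$, with $|\chi'|\le2/r_0$. For $b\in L^2(0,\pi)$ put
$$f_\mu=\chi'(r)\,r^{-1/2}e^{i\mu r}b(\theta),\qquad F_j(x,b)=\int_Bu_jf_{\lambda_j},$$
where $f_\mu$ is taken to be zero outside the half-disc. We establish three facts about $F_j$.

First, $u_j$ has an expansion $\sum_ka_kJ_k(\lambda_jr)\sin k\theta$ in the half-disc, with $a_1=-2\psi_j(x)$. Hence
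\begin{equation}\label{F1}
F_j(x,\sin\theta)=\kappa_j\psi_j(x),\qquad\kappa_j=-\pi\int\chi'(r)\,r^{1/2}e^{i\lambda_jr}J_1(\lambda_jr)\,dr .
\end{equation}
The asymptotics of $J_1$ give $|\kappa_j|=(\pi/2\lambda_j)^{1/2}(1+O(\lambda^{-1}))$, so that $|\kappa_j|\ge\lambda_j^{-1/2}$.

Second, with an absolute constant $C$,
\begin{equation}\label{F2}
\sum_{\lambda\le\lambda_j\le2\lambda}|F_j(x,b)|^2\le C\lambda\|b\|_{L^2(0,\pi)}^2 .
\end{equation}
Indeed $\|f_\mu\|^2\le Cr_0^{-1}\|b\|^2$ and $\|\partial_\mu f_\mu\|\le2r_0\|f_\mu\|$. If $\lambda_j$ lies in an interval $J$ of length $1/r_0$, then
$$|F_j(x,b)|^2\le2r_0\int_J|\langle u_j,f_\mu\rangle|^2\,d\mu+\frac2{r_0}\int_J|\langle u_j,\partial_\mu f_\mu\rangle|^2\,d\mu .$$
By Bessel's inequality, the sum over $\lambda_j\in J$ is at most $Cr_0^{-1}\|b\|^2$. At most $2\lambda r_0$ such intervals cover $[\lambda,2\lambda]$, and \eqref{F2} follows.

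Third, we transport $F_j$ along a strip. Let $q$ be good, let $n\in\mathcal A_q$, and put
$$b_q=\phi_q(\theta)\sin\theta,\qquad\Phi=r^{-1/2}e^{i\lambda_jr}b_q(\theta).$$
A direct computation gives
$$(\lambda_j^2-\Delta)(\chi\Phi)=(2i\lambda_j\chi'+\chi'')\Phi+\chi\,r^{-5/2}e^{i\lambda_jr}\big(b_q''+\tfrac14b_q\big).$$
Apart from $2i\lambda_j\chi'\Phi$, the right side has norm $O(T^4)$ in $L^2(D_{q,n})$. By Lemma~\ref{strip}(ii), a point of $X$ has $O(T/w)=O(T^2)$ preimages in $D_{q,n}$, so $u_j\circ E_x$ has norm $O(T)$ there.

Apply Green's formula on $D_{q,n}$ to $\chi\Phi$ and $u_j\circ E_x$. The first function vanishes near the apex and near the two long sides, and the second vanishes on the base. We obtain
$$-2i\lambda_jF_j(x,b_q)+O(T^5)=\epsilon_{q,n}\lambda_j\int_{\Sigma_{q,n}}\Phi\cdot(\psi_j\circ E_x).$$
Averaging over $n\in\mathcal A_q$ and summing over the good $q$ gives
\begin{equation}\label{F3}
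\sum_{q\text{ good}}F_j(x,b_q)=(K_{\lambda_j}\psi_j)(x)+O(T^7/\lambda).
\end{equation}

Now let $b^x=\sin\theta-\sum_{q\text{ good}}b_q$. This function lies between $0$ and $\sin\theta$, and it vanishes whenever $(x,\theta)\in\mathcal G$. By Lemma~\ref{good}, $\int_{\Gamma_\eta}\|b^x\|^2\,dx\le C_B\eta$. By \eqref{F2}, the functions $R_j(x)=F_j(x,b^x)$ therefore satisfy
$$\sum_{\lambda\le\lambda_j\le2\lambda}\lambda_j\|R_j\|^2_{L^2(\Gamma_\eta)}\le C_B\eta\lambda^2 .$$
Combine this with parts (ii) and (iii) of Lemma~\ref{trace} and with Chebyshev's inequality. We find $c_1>0$, depending only on $B$, such that all but $C_B\eta\lambda^2$ of the indices satisfy
$$\|\psi_j\|_{L^2(\Gamma_\eta)}\ge c_1,\qquad\lambda_j^{1/2}\|R_j\|_{L^2(\Gamma_\eta)}\le c_1/2 .$$
By \eqref{F1} and \eqref{F3}, on $\Gamma_\eta$ we have
$$K_{\lambda_j}\psi_j=\kappa_j\psi_j-R_j+O(T^7/\lambda).$$
Since $T^7/\lambda=o(\lambda^{-1/2})$, pairing with $\psi_j$ gives \eqref{rep} for these indices.
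\end{proof}

The second property is a bound on the fourth moment of the kernel. It rests on the fact that the lengths of different orbits seldom satisfy an additive relation.

\begin{lem}\label{distances}
Let $R\ge1$ and $0<\rho\le1$. Let $p_1,\dots,p_4\in\mathbb C$ satisfy $|p_k|\le R$ and $\operatorname{Im}p_k\ge1/R$. Suppose that any two of them are either equal or at least $\rho$ apart, and that the sets $\{p_1,p_2\}$ and $\{p_3,p_4\}$ are different. Put
$$f(t)=|t-p_1|+|t-p_2|-|t-p_3|-|t-p_4| .$$
Then, for $0<\eps\le1$, the set $\{t\in[-1,1]:|f(t)|\le\eps\}$ has measure at most $C_R\,\eps^{1/6}\rho^{-1}$.
\end{lem}

\begin{proof}
In this proof the constants depend only on $R$, and $\|\cdot\|$ is a fixed norm on polynomials of degree at most $6$. By the Remez inequality, a real polynomial $\Pi$ of degree at most $d$ satisfies $|\Pi|\le\eps$ on a subset of $[-1,1]$ of measure $O((\eps/\|\Pi\|)^{1/d})$. Put $Q_k(t)=(t-p_k)(t-\overline{p_k})$ and $d_k=\sqrt{Q_k}=|t-p_k|$.

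Suppose first that $p_1=p_2$ and $p_3=p_4$. Then $Q_1-Q_3=O(|f|)$ on $[-1,1]$. This polynomial has degree at most $1$, and evaluating it at $p_1$ shows that its norm is $\gtrsim\rho$. The result follows in this case.

Otherwise we may assume by symmetry that $p_3\ne p_4$. Define
$$A=Q_1+Q_2-Q_3-Q_4,\qquad D=Q_1Q_2-Q_3Q_4,\qquad H=4D-A^2,$$
and $\Pi=H^2-16A^2Q_3Q_4$. The leading terms cancel, so these have degrees at most $1$, $3$, $3$ and $6$ respectively. We have
\begin{align*}
f\cdot(d_1+d_2+d_3+d_4)&=A+2d_1d_2-2d_3d_4,\\
(A+2d_1d_2-2d_3d_4)(2d_1d_2+2d_3d_4-A)&=H+4Ad_3d_4,\\
(H+4Ad_3d_4)(H-4Ad_3d_4)&=\Pi .
\end{align*}
Hence $\Pi=O(|f|)$ on $[-1,1]$, and it suffices to show that $s:=\|\Pi\|^{1/2}\gtrsim\rho^3$.

At the four points $p_3,p_4,\overline{p_3},\overline{p_4}$ we have $H^2=\Pi$, so $|H|\lesssim s$ there. Lagrange interpolation gives $\|H\|\lesssim s/\rho$. Next, $16A^2Q_3Q_4=H^2-\Pi$ gives $\|A\|\lesssim s/\rho$. As $\|A\|\lesssim1$, it follows that $\|D\|\lesssim s/\rho$. Finally, some $p_k$ belongs to only one of the two sets, and at this point $|D(p_k)|\gtrsim\rho^2$. Thus $s\gtrsim\rho^3$.
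\end{proof}

\begin{lem}\label{fourth}
Put $K^0_\mu=K_\mu$ and $K^1_\mu=T^{-1}\partial_\mu K_\mu$. For $k=0,1$,
$$\int_\lambda^{3\lambda}\|K^k_\mu\|^4_{L^4(\partial B\times\partial B)}\,d\mu\lesssim\lambda T^{-5/4}.$$
\end{lem}

\begin{proof}
Passing from $K^0_\mu$ to $K^1_\mu$ multiplies $a(x,p)$ by the bounded factor $i|x-p|/T$, so the same argument applies to both. Insert a nonnegative smooth cutoff in $\mu/\lambda$, expand the fourth power, and integrate by parts twice in $\mu$. This gives
\begin{equation}\label{quad}
\frac1\lambda\int_\lambda^{3\lambda}|K^k_\mu(x,y)|^4\,d\mu\lesssim\sum_{p_1,\dots,p_4}\frac{|a(x,p_1)\cdots a(x,p_4)|}{(1+\lambda|f(x)|)^2},
\end{equation}
where the sum is over points with $E_x(p_l)=y$, and
$$f(x)=|x-p_1|+|x-p_2|-|x-p_3|-|x-p_4| .$$
The terms with $\{p_1,p_2\}=\{p_3,p_4\}$ add up to at most $2S(x,y)^2$. By \eqref{S}, the integral of this over $x$ and $y$ is $O(T^{-5/4})$.

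For the other terms, fix $y$ and divide the sides of $B$ into $O(T)$ intervals $I$ of length at most $c_0w/2$. Let $\mathcal P$ be the set of points $p$ such that $a(x,p)\ne0$ and $E_x(p)=y$ for some $x\in I$. By Lemma~\ref{strip}(ii), $\mathcal P$ is $c_0w/2$-separated. It lies in a disc of radius $O(T)$, so it has $O(T^4)$ elements. There are thus $O(T^{16})$ quadruples to consider on $I$, each with numerator $O(T^{-6})$.

The part of $I$ where $|f|>T^7/\lambda$ contributes $O(|I|\,T^{16-6-14})$, which sums to $O(T^{-4})$ over all $I$.

On the rest of $I$ we use Lemma~\ref{distances}. Take the line containing $I$ as the real axis, put the origin in $I$, and divide all lengths by $T$. By \eqref{amp}, the lemma applies with $R=O(1)$, $\rho\gtrsim T^{-2}$ and $\eps=T^6/\lambda$. In the original scale it gives
$$|\{x\in I:|f(x)|\le T^7/\lambda\}|\lesssim T\cdot(T^6/\lambda)^{1/6}\cdot T^2=T^4\lambda^{-1/6}.$$
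Summing over quadruples and intervals, we get a contribution
$$O\big(T\cdot T^{16}\cdot T^{-6}\cdot T^4\lambda^{-1/6}\big)=O(T^{15}\lambda^{-1/6})=O(T^{-5/3}),$$
because $\lambda\ge T^{100}$. Integration in $y$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{beyond}]
Put $\sigma=\lambda^{-\frac12+\frac1{900}}$. Let $\mathcal B$ be the set of $j$ with $\lambda\le\lambda_j\le2\lambda$ that satisfy both \eqref{rep} and $\|\psi_j\|_1^2\le\sigma$. We will show that $|\mathcal B|=o(\lambda^2)$.

Cover $[\lambda,2\lambda]$ by disjoint intervals $J\subset[\lambda,3\lambda]$ of length $1/T$, and put $\mathcal B_J=\{j\in\mathcal B:\lambda_j\in J\}$. Let $H$ be any kernel on $\partial B\times\partial B$ and let $t>0$. Split $H=H'+H''$, where $H'=H\mathbf 1_{|H|\le t}$. Then
$$|\langle H'\psi_j,\psi_j\rangle|\le t\sigma\quad(j\in\mathcal B),\qquad\|H''\|_{L^2}\le t^{-1}\|H\|_{L^4}^2 .$$
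Lemma~\ref{trace}(ii), applied to each function $H''(x,\cdot)$, gives
$$\sum_{j\in\mathcal B_J}\|H''\psi_j\|_2^2\le C_B\|H''\|_{L^2}^2 .$$
As $\|\psi_j\|_2\le C_B$, we conclude that
\begin{equation}\label{split}
\sum_{j\in\mathcal B_J}|\langle H\psi_j,\psi_j\rangle|\le t\sigma|\mathcal B_J|+C_B\,t^{-1}|\mathcal B_J|^{1/2}\|H\|_{L^4}^2 .
\end{equation}

The kernel in \eqref{rep} depends on $j$. As in Gallagher's proof of the large sieve, we remove this dependence by the fundamental theorem of calculus: for $\lambda_j\in J$,
$$|\langle K_{\lambda_j}\psi_j,\psi_j\rangle|\le\sum_{k=0}^1T\int_J|\langle K^k_\mu\psi_j,\psi_j\rangle|\,d\mu .$$
Sum this over $j\in\mathcal B_J$, and use \eqref{rep} on the left. On the right, use \eqref{split} with $t=\frac14c_B\lambda^{-1/2}\sigma^{-1}$, where $c_B$ is the constant in \eqref{rep}. The terms $t\sigma|\mathcal B_J|$ are absorbed by the left side, and the Cauchy--Schwarz inequality then gives
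$$|\mathcal B_J|\lesssim\lambda^2\sigma^2\sum_{k=0}^1T\int_J\|K^k_\mu\|^4_{L^4}\,d\mu .$$
Summing over $J$ and applying Lemma~\ref{fourth}, we find
$$|\mathcal B|\lesssim\lambda^3\sigma^2T^{-1/4}\lesssim\lambda^{2+\frac1{450}-\frac1{400}}=o(\lambda^2).$$

Together with Lemma~\ref{reproduce}, this shows that
$$\limsup_{\lambda\to\infty}\ \lambda^{-2}\,\#\big\{j:\lambda\le\lambda_j\le2\lambda,\ \|\psi_j\|_1^2\le\lambda^{-\frac12+\frac1{900}}\big\}\le C_B\eta .$$
The left side does not depend on $\eta$, so it is zero. By Weyl's law, $(L_a)$ holds with $a=\frac12+\frac1{900}$.
\end{proof}

\begin{rem}
Nodal domains enter the argument only through Lemma~\ref{signs}, and only those whose closure meets the boundary are used there. Theorems~\ref{ThmPoly} and~\ref{ThmLip} therefore remain true if $N(u_j)$ counts these domains alone. They also hold with $N(u_j)$ replaced by the least number of arcs of constant sign of $\psi_j$ into which the boundary can be divided.
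\end{rem}

\end{document}
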